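\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dbar}{\bar\partial}

\begin{document}
\title{Hilbert's Lemniscate Theorem\\ in Several Complex Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Hilbert's lemniscate theorem holds in $\C^d$. Between a polynomially convex compact set and any of its neighborhoods lies a full sublevel set $\{\max_j|F_j|\leq 1\}$ of exactly $d$ polynomials, which have the same degree $N$ and no common zero at infinity. More precisely, every continuous (weighted) extremal function is a uniform limit of functions $\frac1N\log|F|$ away from the support of its equilibrium measure. All $N^d$ zeros of $F=(F_1,\dots,F_d)$ approach this support, and they equidistribute. An analogous result holds on every projective manifold. It follows that filled Julia sets approximate all polynomially convex compacta, and that continuous maximal plurisubharmonic functions are, locally, uniform limits of real-analytic ones. In the construction, $d-1$ components of $F$ are powers of random polynomials.
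\end{abstract}

\section{Introduction}
Let $d\geq 2$. A polynomial mapping $F=(F_1,\dots,F_d):\C^d\to\C^d$ is {\it regular of degree $N$} if its components have degree $N$ and their homogeneous parts of degree $N$ vanish simultaneously only at the origin. Such a mapping has $N^d$ zeros, counted with multiplicity. Its {\it lemniscate}
$$\Pi(F):=\{z\in\C^d:\ |F_j(z)|\leq 1,\ j=1,\dots,d\}$$
is compact and polynomially convex, with the explicit extremal plurisubharmonic (psh) function $\frac1N\log^+\max_j|F_j|$. We prove that {\it for every polynomially convex compact set $K\subset\C^d$ and every neighborhood $U$ of $K$ there is a regular mapping $F$ with}
\begin{equation}\label{hilb}
K\subset \Pi(F)\subset U .
\end{equation}

Our starting point is the work of Bayraktar, Bloom and Levenberg \cite{BBL} on recovering the extremal function $V_K$, or its weighted version $V_{K,Q}$, from polynomials. For a wide class of bases $\{p_{nj}\}$ of the polynomials of degree at most $n$, they show that $\frac1{2n}\log\sum_j|p_{nj}|^2\to V_{K,Q}$ locally uniformly. This takes about $n^d/d!$ polynomials. They also show that one random combination of the $p_{nj}$ recovers $V_{K,Q}$, but then the convergence is only in $L^1_{loc}$. How many polynomials does uniform convergence off $K$ require? At least $d$ are needed, and we show that $d$ suffice: if $V_{K,Q}$ is continuous, there is a sequence of regular mappings $F$ with
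\begin{equation}\label{unif}
\frac{1}{2\deg F}\log\sum_{j=1}^d|F_j|^2\to V_{K,Q}
\end{equation}
uniformly outside each neighborhood of the support of the equilibrium measure. The difficulty is that {\it every} zero of $F$ must lie near this support. For $d$ independent Gaussian polynomials, Bloom and Shiffman \cite{BS} proved that most of the zeros do. But even for the ball, the expected number of exceptions has order $n^{d-1}$.

In one variable (\ref{hilb}) is due to Hilbert \cite{Hi}, and Fekete polynomials give both (\ref{hilb}) and the convergence of $\frac1N\log|F|$ to the Green function. The proofs rest on the possibility of prescribing the zeros of a polynomial. Lindsey \cite{Li} and Lindsey and Younsi \cite{LY} used such polynomials to determine which planar sets can be approximated by filled Julia sets.

In several variables a generic set of $N^d$ points is not the zero set of a regular mapping once $N$ is large. Bishop \cite{Bi} showed that $K$ can be approximated by a union of {\it some of the components} of a set defined by $d$ inequalities. Bloom, Levenberg and Lyubarskii \cite{BLL} proved a lemniscate theorem for circled sets in $\C^2$. For general $K$, Nivoche \cite{Ni2} refined Bishop's construction so that the chosen components contain almost all of the zeros. Related constructions occur in the solution of Zaharjuta's conjecture on multipole Green functions by Nivoche \cite{Ni1} and Poletsky \cite{Po}. To our knowledge, it has remained open whether the other components can be eliminated.

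We deduce (\ref{hilb}) and (\ref{unif}) from a necessary and sufficient condition valid on any projective manifold, Theorem \ref{main}. In section 2 we replace the extremal function by a smooth strictly psh function whose Monge-Amp\`ere density is very small in the region where zeros are forbidden. In section 3 we use $d-1$ random polynomials to cut out a curve whose geometry is bounded by constants depending only on $d$. Because these constants do not deteriorate with the density, the smooth function is uniformly close to a harmonic one on the part of the curve in the forbidden region. It is then also close to a pluriharmonic function on a tube around that part. Outside the tube one of the $d-1$ polynomials is large, and a method of Duval and Sibony \cite{DS} gives a last polynomial which is large on the tube. Section 4 contains the main theorems, with applications to Julia sets and to the homogeneous Monge-Amp\`ere equation.

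\section{Deterministic results}

\subsection{Extremal functions and metrics}
Let $L(\C^d)$ be the class of psh functions bounded above by $\log^+|z|+O(1)$. For $K\subset\C^d$ compact and $Q$ continuous on $K$, put
$$V_{K,Q}:=\sup\{u\in L(\C^d):\ u\leq Q \hbox{ on } K\},\qquad V_K:=V_{K,0}.$$
The set $K$ is called regular if $V_K$ is continuous. If $K$ is locally regular then every $V_{K,Q}$ is continuous; see \cite{BBL}. We write $dd^c=\frac i\pi\partial\dbar$. When $V_{K,Q}$ is continuous, the equilibrium measure $\mu_{K,Q}:=(dd^cV_{K,Q})^d$ is a probability measure on $K$.

To treat the hyperplane at infinity like any other part of the space, we work on a connected projective manifold $X$ of dimension $d$ with a very ample line bundle $\cL$. A {\it metric} $\phi$ on $\cL$ is given by a function in each local frame, and a section $s$ of $\cL^n$ has length $|s|_{n\phi}=|s|e^{-n\phi}$. For a tuple of sections, $|s|$ is the Euclidean norm, and $\frac1n\log|s|$ is a psh metric. We call $\phi$ {\it positive} if it is smooth and its curvature $\omega=dd^c\phi$ is a K\"ahler form. A function $\psi$ is then {\it $\omega$-psh} if $\phi+\psi$ is psh. For $(X,\cL)=(\PP^d,\mathcal O(1))$, sections of $\cL^N$ are polynomials of degree at most $N$, and psh metrics correspond to functions in $L(\C^d)$. A $d$-tuple of sections is a regular mapping exactly when it has no zero at infinity.

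We use the following standard results.
\begin{enumerate}
\item[(A)] (See \cite{GZ}.) Every psh metric is a decreasing limit of positive metrics. If $\varphi$ is a continuous metric, the psh metrics $\psi$ with $\sup_X(\psi-\varphi)=0$ form a compact set in $L^1$.
\item[(B)] (Domination principle, see \cite{GZ}.) If $\varphi$ is a continuous psh metric, $\psi$ is a psh metric, and $\psi\leq\varphi$ almost everywhere for $(dd^c\varphi)^d$, then $\psi\leq\varphi$ on $X$.
\item[(C)] (Aubin \cite{Au}, Yau \cite{Y}.) Given a K\"ahler form $\omega_0$ on $X$, a smooth function $f>0$ and $\beta>0$, there is a smooth $u$ with $\omega_0+dd^cu>0$ and $(\omega_0+dd^cu)^d=e^{\beta u}f\omega_0^d$.
\item[(D)] (H\"ormander, Demailly \cite{De}.) Let $M$ be a projective or Stein manifold with a K\"ahler form $\omega$ and canonical bundle $\cK_M$. Let $\mathcal F$ be a line bundle with a continuous metric such that $\mathcal F\otimes\cK_M^{-1}$ has curvature at least $\omega$. Then every $\dbar$-closed $\mathcal F$-valued $(0,1)$-form $\alpha$ in $L^2$ equals $\dbar r$ with $\|r\|_{L^2}\leq C\|\alpha\|_{L^2}$, where $C$ depends only on $\dim M$.
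\end{enumerate}

\begin{remark}\label{infty}
If $V_{K,Q}$ is continuous on $\C^d$, the corresponding metric $\varphi$ is continuous on $\PP^d$. Indeed, let positive metrics $\varphi_k$ decrease to $\varphi$, and let $\epsilon>0$. By Dini's theorem $\varphi_k\leq Q+\epsilon$ on $K$ for large $k$. Hence $\varphi_k\leq\varphi+\epsilon$ on $\C^d$, and so on $\PP^d$. In particular $(dd^c\varphi)^d$ has no mass at infinity and equals $\mu_{K,Q}$.
\end{remark}

\begin{definition}
Let $\varphi$ be a continuous psh metric. An open set $G\subset X$ is {\it dominating for $\varphi$} if every psh metric $\psi$ with $\psi\leq\varphi$ on $G$ satisfies $\psi\leq \varphi$ on $X$.
\end{definition}

By (B), any neighborhood of the support of $(dd^c\varphi)^d$ is dominating. So is any open set containing Lebesgue almost all of such a neighborhood, since an inequality between psh functions which holds almost everywhere on an open set holds throughout that set.

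\subsection{Nearly degenerate positive metrics}
In the next result it is essential that $\rho$ and $a$ do not depend on $\delta$. The use of (C) with large $\beta$ to approximate an envelope follows Berman \cite{Be}.

\begin{proposition}\label{degen}
Let $G$ be dominating for a continuous psh metric $\varphi$, and let $0<\epsilon\leq1/4$. There are a positive metric $\rho$ and a number $a\in(0,\epsilon]$ with the following property. For every $\delta>0$ there is a positive metric $\phi=\rho+u$ such that
\begin{itemize}
\item[(i)] $|\phi-\varphi|\leq3\epsilon$ and $0\leq u\leq1$ on $X$;
\item[(ii)] $u\geq4a$ on $X\setminus G$;
\item[(iii)] $(dd^c\phi)^d\leq\delta\,(dd^c\rho)^d$ on $\{u\geq a\}$.
\end{itemize}
\end{proposition}

\begin{proof}
Take closed coordinate balls $D_1,D_2,\dots\subset G$ whose interiors cover $G$. For some $k$, the set $D:=D_1\cup\dots\cup D_k$ satisfies
\begin{equation}\label{almostdom}
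\psi \hbox{ psh},\quad \psi\leq\varphi\hbox{ on }D\quad\Longrightarrow\quad\psi\leq\varphi+\epsilon\hbox{ on }X.
\end{equation}
Otherwise, after subtracting positive constants, we would have psh metrics $\psi_k\leq\varphi$ on $D_1\cup\dots\cup D_k$ with $\sup_X(\psi_k-\varphi)=\epsilon$. A limit point, given by (A), would contradict the hypothesis on $G$.

By (A) and Dini's theorem there is a positive metric $\rho$ with $|\rho-\varphi|\leq\epsilon$. Put $\omega_0=dd^c\rho$. Choose smooth functions $f,\theta:X\to[0,1]$ such that $f$ is positive exactly on the union of the interiors of $D_1,\dots,D_k$, while $\theta=0$ near $D$ and $\theta=1$ on $X\setminus G$. Fix $a\in(0,\epsilon]$ with $\omega_0+4a\,dd^c\theta\geq\omega_0/2$. For $\beta\geq1$ and $0<t\leq1/2$, use (C) to solve
\begin{equation}\label{MA}
(\omega_0+dd^cu)^d=e^{\beta u}\big((1-t)f+t\big)\omega_0^d .
\end{equation}
At a minimum point of $u$ the left side is at least $\omega_0^d$, so $u\geq0$. Integrating (\ref{MA}) and using $e^{\beta u}\geq\beta u$ gives $\int uf\omega_0^d\leq\frac2\beta\int\omega_0^d$. By (A) the solutions therefore form a relatively compact family in $L^1$, and each limit as $\beta\to\infty$ vanishes on $\{f>0\}$. Such a limit vanishes on all of $D$, because a ball is not thin at its boundary points. By Hartogs' lemma we can fix $\beta$ so that $u<a$ on $D$ for all $t$.

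Now $\phi:=\rho+u\leq\varphi+2\epsilon$ on $D$, so (\ref{almostdom}) gives $\phi\leq\varphi+3\epsilon$ and $u\leq4\epsilon$ on $X$. This proves (i). Off $D$ we have $(dd^c\phi)^d\leq te^{\beta}\omega_0^d$. Choosing $t$ with $te^\beta<\min(\delta,2^{-d})$ gives (iii). Finally, at a minimum point of $u-4a\theta$ we have $dd^c\phi\geq\omega_0/2$. This point must lie in $D$, where $u-4a\theta=u\geq0$. Thus $u\geq4a\theta$ on $X$, which gives (ii).
\end{proof}

\subsection{Sections which are large on a flat set}
The following is a variant of an argument of Duval and Sibony \cite{DS}; see also Guedj \cite{Gu}.

\begin{proposition}\label{flat}
Let $\phi$ be a positive metric, $\omega=dd^c\phi$ and $a>0$. Let $\psi_0\leq3a$ be a continuous $\omega$-psh function on $X$. Suppose that on $T:=\{\psi_0<a\}$ there is a smooth function $g$ with $dd^cg=-\omega$ and $|g|\leq a/4$. Then every positive integer $n$ has arbitrarily large multiples $N$ for which some $q\in H^0(X,\cL^N)$ satisfies
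$$|q|_{N\phi}\leq e^{4aN}\ \hbox{ on }X,\qquad |q|_{N\phi}\geq e^{-aN}\ \hbox{ on }\{\psi_0\leq-a\}.$$
\end{proposition}

\begin{proof}
Put $\psi=\max(\psi_0,g)$ on $T$ and $\psi=\psi_0$ elsewhere. The set $T_1:=\{\psi_0\leq a/2\}$ is compact in $T$, and $\psi=\psi_0\geq g+a/4$ on $T\setminus T_1$. Hence $\psi$ is continuous and $\omega$-psh, and $\psi\leq3a$. On the open set $T_0:=\{\psi_0<-a/2\}$ we have $\psi=g$.

The metric $\phi+g$ is flat on $T$. Cover $T_1$ by finitely many small geodesically convex balls $U_i\Subset T$, carrying holomorphic frames $e_i$ of $\cL$ with $|e_i|_{\phi+g}=1$. On the connected set $U_i\cap U_j$ we have $e_i=c_{ij}e_j$, with $c_{ij}$ a constant of modulus one. By Dirichlet's approximation theorem, we may let $N\to\infty$ through multiples of $n$ in such a way that $c_{ij}^N\to1$ for all $i,j$.

Take $\chi_i\in C_c^\infty(U_i)$ with $\sum\chi_i=1$ near $T_1$, and put $s=\sum\chi_ie_i^N$. On $U_j$ we have $s=(\sum_i c_{ij}^N\chi_i)e_j^N$. Thus $s$ and $\dbar s$ are bounded in the metric $N(\phi+g)$, and $\dbar s\to0$ uniformly on $T_1$ in this metric. Since $\psi\geq g$ on $T$ and $\psi\geq g+a/4$ on $T\setminus T_1$,
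$$\sup_X|s|_{N(\phi+\psi)}=O(1),\qquad \sup_X|\dbar s|_{N(\phi+\psi)}\to0 .$$
The metric $N\phi+(N-N_0)\psi$ has curvature at least $N_0\omega$, so (D) applies to it for a fixed large $N_0$. It differs from $N(\phi+\psi)$ by a fixed bounded function. We obtain $r$ with $\dbar r=\dbar s$ and $\int|r|^2_{N(\phi+\psi)}\omega^d\to0$.

The section $q:=s-r$ is holomorphic and $\int|q|^2_{N\phi}\omega^d=O(e^{6aN})$. The sub-mean value inequality on balls of radius $N^{-1/2}$ gives $|q|_{N\phi}=O(N^{d/2}e^{3aN})$. On $U_j\cap T_0$ the holomorphic functions $q/e_j^N$ tend to $1$ in $L^2$, hence locally uniformly. So for large $N$ we have $|q|_{N\phi}\geq\frac12e^{Ng}\geq e^{-aN}$ on the compact set $\{\psi_0\leq-a\}\subset T_0$.
\end{proof}

\section{Random complete intersections}
Let $\phi$ be a positive metric and $\omega=dd^c\phi$. Each $x\in X$ is the center of a {\it normal chart}: a coordinate $z\in B(0,r_0)$ and a frame $e_x$ of $\cL$ in which
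$$\phi(z)=|z|^2+O(|z|^3).$$
We obtain these from a fixed finite atlas by making affine changes of coordinates and multiplying frames by exponentials of quadratic polynomials, so all estimates are uniform in $x$. Lengths are measured in the K\"ahler metric of $\omega$, normalized to be Euclidean at the centers. We take $r_0$ so small that in each chart $\phi\geq|z|^2/2$ and distances are distorted by a factor of at most $2$. For a section $s$ of $\cL^n$, or a tuple of sections, write
$$s^x(Z):=(s/e_x^n)(Z/\sqrt n).$$
For bounded $Z$, the length $|s|_{n\phi}$ at the point $Z/\sqrt n$ is $|s^x(Z)|e^{-|Z|^2+o(1)}$.

For a $(d-1)\times d$ matrix $M$, let $\sigma(M):=\min_{|h|=1}|hM|$ be its least singular value. Constants $C_d,c_d>0$ depend only on $d$. All other constants, the symbols $O$ and $o$, and the meaning of ``large $n$'' may depend on $X$, $\cL$ and $\phi$.

\begin{theorem}\label{trans}
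There is $\eta>0$, depending only on $d$, with the following property. For every positive metric $\phi$ and all large $n$ there is $p\in H^0(X,\cL^n)^{d-1}$ with
\begin{equation}\label{tr}
|p|_{n\phi}\leq1\ \hbox{ on } X,\qquad |p^y(0)|+\sigma(Dp^y(0))\geq\eta\ \hbox{ for all }y\in X.
\end{equation}
\end{theorem}

\noindent Sections of this kind go back to Donaldson \cite{Do} and, in higher codimension, to Auroux \cite{Ar}. We need $\eta$ to be independent of $\phi$, and we give a proof by random sections. It uses the Lov\'asz local lemma \cite[Chapter 5]{AS}: suppose that each of finitely many events has probability at most $b$ and is independent of the family of all the others except at most $m$. If $eb(m+1)\leq1$, then with positive probability none of the events occurs.

\begin{proof}
Let $\chi$ be a cutoff function supported in $B(0,r_0/4)$, with $0\leq\chi\leq 1$ and $\chi=1$ near $0$. In the normal chart at $x$ put $Z_0=1$ and $Z_j=\sqrt nz_j$. The sections $\chi Z_je_x^n$, $0\leq j\leq d$, have $\dbar$ of length $O(e^{-cn})$. Apply (D), and then the interior estimate
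$$|r(0)|\leq C_d\big(\varrho^{-d}\|r\|_{L^2(B(0,\varrho))}+\varrho\sup_{B(0,\varrho)}|\dbar r|\big)$$
with $\varrho=n^{-1/2}$ in each normal chart. After decreasing $c$, this gives holomorphic sections $\tau_{x,j}$ with $\sup_X|\tau_{x,j}-\chi Z_je_x^n|_{n\phi}=O(e^{-cn})$. Note that $|\chi Z_je_x^n|_{n\phi}\leq C_de^{-\sqrt n\dist(x,\cdot)}$.

Let $\Lambda\subset X$ be a maximal $n^{-1/2}$-separated set. It has $O(n^d)$ points, and a ball of radius $R/\sqrt n\leq r_0/2$ contains at most $C_d(1+R)^{2d}$ of them. Hence for each fixed $R\geq0$, all large $n$ and all $y\in X$,
\begin{equation}\label{tail}
\sum_{x\in\Lambda,\ \dist(x,y)\geq R/\sqrt n}\ \sum_{j=0}^d|\tau_{x,j}(y)|_{n\phi}\leq C_de^{-R/2}.
\end{equation}
Consider the random tuple
$$p=\sum_{x\in\Lambda}\sum_{j=0}^da_{x,j}\tau_{x,j},$$
where the $a_{x,j}$ are i.i.d. and uniform in the unit ball of $\C^{d-1}$. Fix $R\geq10$ and put $t=R^{-d-1}$. For $x\in\Lambda$, keep only the terms whose centers are within $R/\sqrt n$ of $x$, and let $P_x(Z)$ be this partial sum in the rescaled chart at $x$. By (\ref{tail}) and Cauchy's estimates, for all values of the coefficients,
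\begin{equation}\label{trunc}
|p|_{n\phi}\leq C_d,\qquad \|P_x\|_{C^2(B(0,3))}\leq C_d,\qquad\|p^x-P_x\|_{C^1(B(0,3))}\leq C_de^{-R/2}.
\end{equation}
Let $\mathcal E_x$ be the event that $|P_x(Z)|+\sigma(DP_x(Z))<t$ for some $|Z|\leq2$.

Fix $|Z|\leq2$ and condition on all coefficients except $a_{x,0},\dots,a_{x,d}$. Then $(P_x(Z),DP_x(Z))$ is an affine function of these, with determinant $1+o(1)$, so its density is at most $C_d$. If $\sigma(M)\leq C_dt$, then some row of $M$ is within $C_dt$ of the span of the other $d-2$ rows, and this span has complex codimension at least $2$. The matrices of norm at most $C_d$ with this property therefore have volume at most $C_dt^4$. It follows that
$$\operatorname{Prob}\big(|P_x(Z)|+\sigma(DP_x(Z))\leq C_dt\big)\leq C_dt^{2(d-1)}t^4 .$$
The ball $|Z|\leq2$ has a $t$-net with $C_dt^{-2d}$ points. By (\ref{trunc}) and a union bound, $\operatorname{Prob}(\mathcal E_x)\leq C_dt^2=C_dR^{-2d-2}$.

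The event $\mathcal E_x$ is independent of the family of $\mathcal E_{x'}$ with $\dist(x,x')>2R/\sqrt n$, and this family omits at most $C_dR^{2d}$ events. For $R$ large, depending only on $d$, the local lemma gives coefficients for which no $\mathcal E_x$ occurs. For such $R$ the last bound in (\ref{trunc}) is also much smaller than $t$, so
$$|p^x(Z)|+\sigma(Dp^x(Z))\geq t/2\qquad(x\in\Lambda,\ |Z|\leq2).$$
Every $y\in X$ corresponds to such a pair $(x,Z)$. On the unit ball $p^y=e^\ell\,p^x\circ\Psi$, where $\Psi$ is the change of rescaled coordinates and $\ell$ is holomorphic with $|\operatorname{Re}\ell|\leq C_d$. Thus $|D\ell(0)|\leq C_d$, while $D\Psi(0)$ and its inverse have norm at most $2$. Hence $|p^y(0)|+\sigma(Dp^y(0))\geq c_dt$. Dividing $p$ by $C_d$ gives (\ref{tr}).
\end{proof}

For $p$ as in (\ref{tr}), put $Y:=\{p=0\}$. Cauchy's estimates and the implicit function theorem give the following for large $n$.
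\begin{enumerate}
\item[(a)] $Y$ is a smooth curve. Along $Y$ the differential of $p$ is independent of frames, and its singular values lie between $\eta\sqrt n$ and $C_d\sqrt n$.
\item[(b)] After a unitary rotation of the normal chart at $x\in Y$, the part of $Y$ in the polydisk of radius $c_d/\sqrt n$ is a graph of slope at most $1$ over the first coordinate.
\item[(c)] If $|p(y)|_{n\phi}\leq c_d$, then $\dist(y,Y)\leq C_d|p(y)|_{n\phi}/\sqrt n$.
\end{enumerate}

The next lemma says that $Y$ cannot stay close to a hyperplane at the scale $n^{-1/2}$. We prove it by passing to a limit curve in $\C^d$; limits of this kind were used by Mohsen \cite{Mo} to study Donaldson's submanifolds.

\begin{lemma}\label{bend}
There is $A\geq1$, depending only on $d$, with the following property. Let $P:B(0,A)\to\C^{d-1}$ be holomorphic with $P(0)=0$ and $|P|\leq2e^{|Z|^2}$, and suppose that $\sigma(DP)\geq\frac\eta2e^{|Z|^2}$ on $\Gamma:=\{P=0\}$. Then no subharmonic function $v$ on $\Gamma$ satisfies
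$$v(0)=0\quad\hbox{and}\quad v(Z)\leq3|Z|^2-A|Z_1|^2\ \hbox{ on }\Gamma.$$
\end{lemma}

\begin{proof}
Suppose that $P_k,v_k$ are counterexamples for $A=k$. Along a subsequence $P_k$ converges locally uniformly to an entire mapping $P$. The set
$$\Gamma_\infty:=\{Z\in\C^d:\ P(Z)=0,\ \sigma(DP(Z))\geq\tfrac\eta2e^{|Z|^2}\}$$
is closed and contains $0$. Near a point of $\Gamma_\infty$ the mapping $P$ is a submersion, so every nearby zero of $P$ is a limit of zeros of $P_k$ and belongs to $\Gamma_\infty$. Thus $\Gamma_\infty$ is a closed smooth curve in $\C^d$. Let $\Gamma_0$ be its component through $0$.

By the implicit function theorem there are holomorphic maps $\zeta_k$ of the closed unit disk into $\{P_k=0\}$, with $\zeta_k(0)=0$, which converge uniformly to a parametrization $\zeta$ of $\Gamma_0$ near $0$. The sub-mean value inequality for $v_k\circ\zeta_k$ gives
$$k\int_0^{2\pi}|Z_1\circ\zeta_k(e^{i\theta})|^2d\theta\leq3\int_0^{2\pi}|\zeta_k(e^{i\theta})|^2d\theta=O(1).$$
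Hence $Z_1\circ\zeta=0$, and $Z_1$ vanishes on $\Gamma_0$.

The rows of $DP$ form a holomorphic frame of the conormal bundle of $\Gamma_0$. Therefore $dZ_1=h\,DP$ along $\Gamma_0$ for a holomorphic map $h:\Gamma_0\to\C^{d-1}$, and $0<|h|\leq\frac2\eta e^{-|Z|^2}$. But $\Gamma_0$ is closed, connected and noncompact, so the maximum principle forces $h=0$. This is a contradiction.
\end{proof}

For the rest of this section, $\rho$ and $a$ are as in Proposition \ref{degen}. Put
\begin{equation}\label{choice}
\kappa:=\frac a{15d},\qquad\delta:=\Big(\frac\kappa A\Big)^d .
\end{equation}
Let $\phi=\rho+u$ be the metric given by Proposition \ref{degen} for this $\delta$, and let $p$ and $Y$ be given by Theorem \ref{trans} for this $\phi$. These choices are not circular, since $A$ does not depend on $\phi$. As before, $\omega=dd^c\phi$ and $\omega_0=dd^c\rho$. We first prove a domination principle on $Y$.

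\begin{proposition}\label{domY}
Let $n$ be large. If $\gamma$ is continuous on $Y$, $dd^c\gamma\geq-\omega$ on $Y$, and $\gamma\leq0$ on $Y\cap\{u<a\}$, then $\gamma\leq\kappa$ on $Y$.
\end{proposition}

\begin{proof}
The function $w:=\gamma-\kappa u$ satisfies $dd^cw\geq\kappa\omega_0-2\omega$ on $Y$. Let $x$ be a maximum point of $w$, and suppose that $u(x)\geq a$. In the normal chart at $x$, the form $2\omega-\kappa\omega_0$ has a potential
$$\Theta(z)=2|z|^2-\kappa H(z)+O(|z|^3),$$
where $H$ is the Levi form of $\rho$ at $x$. By Proposition \ref{degen}(iii), $\det H\geq1/\delta$. So after a unitary rotation, $\kappa H(z)\geq\kappa\delta^{-1/d}|z_1|^2=A|z_1|^2$.

For large $n$, independently of $x$ and $\gamma$, the mapping $P=p^x$ satisfies the hypotheses of Lemma \ref{bend}, by (\ref{tr}) and (a). The function
$$v(Z):=n\big(w-w(x)+\Theta\big)(Z/\sqrt n)$$
is subharmonic on $\{P=0\}\cap B(0,A)$ and vanishes at $0$. Moreover $v(Z)\leq n\Theta(Z/\sqrt n)\leq3|Z|^2-A|Z_1|^2$. This contradicts the lemma. Hence $u(x)<a$, so $w(x)\leq0$ and $\gamma\leq\kappa u\leq\kappa$.
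\end{proof}

In particular no component of $Y$ lies in $\{u\geq a\}$, as one sees by taking for $\gamma$ the indicator function of such a component. Choose a regular value $a'\in(a,5a/4)$ of $u|_Y$, and put $\Sigma:=Y\cap\{u>a'\}$. Every component of $\Sigma$ has nonempty smooth boundary. Thus $\Sigma$ is Stein, and we can solve
$$dd^c\gamma=-\omega\ \hbox{ on }\Sigma,\qquad\gamma=0\ \hbox{ on }\partial\Sigma .$$
The solution is superharmonic, hence nonnegative. Extend it by zero to $Y$. Then $\phi+\gamma$ is subharmonic on $Y$, since $\phi+\gamma\geq\phi$ with equality on $\partial\Sigma$. Proposition \ref{domY} gives
\begin{equation}\label{gam}
0\leq\gamma\leq\kappa .
\end{equation}
So $\phi$ is within $\kappa$ of a flat metric on $\Sigma$. The bound (\ref{gam}) also allows us to solve $\dbar$ on $\Sigma$ in very negative bundles with a small exponential loss. Below, $\cL$ and $\cK_Y$ carry the metrics induced by $\phi$ and $\omega$. Let $\xi_0,\dots,\xi_m$ be a basis of $H^0(X,\cL)$.

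\begin{lemma}\label{corona}
For large $n$ there are holomorphic sections $k_i$ of $\cL^{-1}$ and $h_{ij}$ of $\cK_Y^{-1}\otimes\cL^{-2}$ on $\Sigma$ with
$$\sum_ik_i\xi_i=1,\qquad\sum_{i<j}h_{ij}(\xi_id\xi_j-\xi_jd\xi_i)=1,$$
whose lengths are at most $e^{4d\kappa n}$ on $Y\cap\{u>3a/2\}$.
\end{lemma}

\begin{proof}
We use the Koszul complex, as in \cite{Ho}. Let $(w_I)$ be either the family $(\xi_i)$ of sections of $\cG=\cL|_Y$, or the family $(\xi_id\xi_j-\xi_jd\xi_i)$ of sections of $\cG=\cK_Y\otimes\cL^2$. Since the $\xi_i$ embed $X$, the sum $\sum|w_I|^2$ lies between positive constants independent of $n$. The local expressions $f_I:=\bar w_I/\sum_J|w_J|^2$ define smooth sections of $\cG^{-1}$ with $\sum f_Iw_I=1$. By (b), $|f_I|=O(1)$ and $|\dbar f_I|=O(\sqrt n)$. The area of $Y$ is $O(n^{d-1})$.

By adjunction, $\cK_Y\cong(\cK_X\otimes\cL^{(d-1)n})|_Y$. The metric coming from the right side has curvature $((d-1)n+O(1))\omega$. By (a), its lengths differ from the original ones by at most a fixed power of $n$. Using this metric on $\cK_Y$, the bundle $\cG^{-2}\otimes\cK_Y^{-1}$ has curvature at least $-(3(d-1)n+O(1))\omega$. Now add $-3dn\gamma$ to the metric of this bundle. The curvature on $\Sigma$ becomes at least $\omega$, and by (\ref{gam}) lengths are multiplied by a factor between $1$ and $e^{3d\kappa n}$.

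By (D) there are sections $b_{IJ}$ of $\cG^{-2}$ on $\Sigma$ with $\dbar b_{IJ}=f_I\dbar f_J$, whose $L^2$ norms in the original metric are at most $n^Ce^{3d\kappa n}$. The sections
$$h_I:=f_I+\sum_J(b_{IJ}-b_{JI})w_J$$
are holomorphic, because $\sum f_Jw_J=1$ and $\sum w_J\dbar f_J=0$. They satisfy $\sum h_Iw_I=1$. For large $n$, the disks in (b) centered in $\{u>3a/2\}$ lie in $\Sigma$. The sub-mean value inequality on these disks gives the pointwise bound.
\end{proof}

We can now extend the flat metric from the curve to a tube.

\begin{proposition}\label{tube}
For large $n$ there is a smooth function $g$ on
$$T:=\{y\in X:\ u(y)>2a,\ |p(y)|_{n\phi}<e^{-an}\}$$
with $dd^cg=-\omega$ and $|g|\leq2\kappa$.
\end{proposition}

\begin{proof}
Put $\lambda:=e^{-an/3}=e^{-5d\kappa n}$. The expression
$$\Phi(x,y):=\sum_{i<j}h_{ij}(x)\big(\xi_i(x)\xi_j(y)-\xi_j(x)\xi_i(y)\big)$$
is a holomorphic section of a line bundle on $\Sigma\times X$. We claim that for each $y\in T$ there is exactly one point $\pi(y)\in Y$ within distance $\lambda$ of $y$ such that $\Phi(\pi(y),y)=0$. We also claim that $\pi$ is holomorphic and $\dist(y,\pi(y))=O(\lambda^2)$.

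Fix a point of $T$. By (c), its coordinates in the normal chart at some $x_0\in Y$ have norm less than $\lambda^3$. Parametrize $Y$ near $x_0$ by the first coordinate $t$, as in (b). For large $n$ this piece of $Y$ lies in $\{u>3a/2\}$. In the frames $e_{x_0}$ and $dt$, the section $\Phi$ is a holomorphic function $\Phi(t,y)$ of size $O(e^{4d\kappa n})$ for $|t|,|y|<c_d/\sqrt n$. By Lemma \ref{corona},
$$\Phi(0,0)=0,\qquad\partial_t\Phi(0,0)=-1 .$$
On half of this domain, Cauchy's estimates bound the first and second derivatives of $\Phi$ by $O(ne^{4d\kappa n})=o(1/\lambda)$. So for $|y|\leq\lambda^3$ and $\lambda^2\leq|t|\leq4\lambda$,
$$|\Phi(t,y)+t|\leq o(1/\lambda)\,(|y|+|t|^2)<|t| .$$
By Rouch\'e's theorem $\Phi(\cdot,y)$ has exactly one zero in $|t|\leq4\lambda$. It is simple and lies in $|t|<\lambda^2$. The disk $|t|\leq4\lambda$ contains all points of $Y$ within distance $\lambda$ of $y$, so the claims follow.

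Next consider the holomorphic section
$$\iota(y):=\sum_ik_i(\pi(y))\,\xi_i(y)$$
of $\cL\otimes\pi^*\cL^{-1}$ on $T$. In the frame $e_{x_0}$ it equals
$$1+\sum_ik_i(\pi(y))\big(\xi_i(y)-\xi_i(\pi(y))\big)=1+O(\lambda).$$
Thus its length $|\iota|$ is $1+o(1)$ uniformly on $T$. In particular $\iota$ has no zeros, and $dd^c\log|\iota|=\pi^*\omega-\omega$. Since $dd^c(\gamma\circ\pi)=-\pi^*\omega$, the function $g:=\gamma\circ\pi+\log|\iota|$ satisfies $dd^cg=-\omega$. The bound on $g$ follows from (\ref{gam}).
\end{proof}

\section{Uniform convergence}
We now state the lemniscate theorem, its weighted counterpart, and the general result which implies both.

\begin{theorem}\label{lemn}
Let $K\subset\C^d$ be a nonempty polynomially convex compact set, and let $U\supset K$ be open. There is a regular polynomial mapping $F$ with
$$K\subset\{\max_j|F_j|<1\}\subset\Pi(F)\subset U .$$
\end{theorem}

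\begin{theorem}\label{weighted}
Let $K\subset\C^d$ be compact, let $Q$ be continuous on $K$, and suppose that $V_{K,Q}$ is continuous. There are regular mappings $F^{(k)}$ of degrees $N_k\to\infty$ such that
\begin{itemize}
\item[(i)] $\frac1{N_k}\log|F^{(k)}|\leq V_{K,Q}$ on $\C^d$;
\item[(ii)] $\frac1{N_k}\log|F^{(k)}|\to V_{K,Q}$ uniformly on $\C^d\setminus U$ for every neighborhood $U$ of the support of $\mu_{K,Q}$; in particular, $U$ contains all zeros of $F^{(k)}$ for large $k$;
\item[(iii)] $N_k^{-d}\sum_{F^{(k)}(z)=0}\delta_z\to\mu_{K,Q}$ weakly, where zeros are counted with multiplicity.
\end{itemize}
If $Q=0$, then moreover $\frac1{N_k}\log^+|F^{(k)}|\to V_K$ uniformly on $\C^d$.
\end{theorem}

\begin{theorem}\label{main}
Let $\cL$ be an ample line bundle on a connected projective manifold $X$ of dimension $d$. Let $\varphi$ be a continuous psh metric on $\cL$, and let $G\subset X$ be open. The following are equivalent.
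\begin{itemize}
\item[(i)] $G$ is dominating for $\varphi$.
\item[(ii)] For every $\epsilon>0$ there are arbitrarily large $N$ and tuples $s\in H^0(X,\cL^N)^d$ with
$$\frac1N\log|s|\leq\varphi\ \hbox{ on }X,\qquad\frac1N\log|s|\geq\varphi-\epsilon\ \hbox{ on }X\setminus G .$$
\end{itemize}
In particular, (ii) holds whenever $G$ contains the support of $(dd^c\varphi)^d$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (i). Replacing $\cL$ by a power, we may suppose that it is very ample. Let $0<\epsilon\leq1/4$. Take $\rho$ and $a$ from Proposition \ref{degen}, and then $\phi=\rho+u$ for the value of $\delta$ in (\ref{choice}). Fix $n$ so large that Proposition \ref{tube} applies and $e^{an}\geq d$. Put
$$v:=\frac1n\log|p|_{n\phi}\leq0,\qquad\psi_0:=\max(v+2a,\ 3a-u).$$
Both $v$ and $-u$ are $\omega$-psh, the latter because $\omega-dd^cu=\omega_0$. So $\psi_0$ is a continuous $\omega$-psh function with $\psi_0\leq3a$. The set $\{\psi_0<a\}$ is exactly the tube $T$ of Proposition \ref{tube}, and $2\kappa\leq a/4$. Hence Proposition \ref{flat} provides an arbitrarily large multiple $N$ of $n$ and a section $q$. Define
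$$s:=\big(p_1^{N/n},\dots,p_{d-1}^{N/n},q\big).$$
On $X$ we have $|s|_{N\phi}\leq\sqrt d\,e^{4aN}\leq e^{5aN}$.

Let $y\in X\setminus G$, so that $u(y)\geq4a$. If $v(y)\leq-3a$, then $\psi_0(y)\leq-a$ and $|q(y)|_{N\phi}\geq e^{-aN}$. If $v(y)>-3a$, then $|p_j(y)|_{n\phi}\geq e^{-4an}$ for some $j$. In both cases $|s(y)|_{N\phi}\geq e^{-4aN}$. Since $a\leq\epsilon$ and $|\phi-\varphi|\leq3\epsilon$, the tuple $e^{-8\epsilon N}s$ satisfies (ii) with $16\epsilon$ in place of $\epsilon$.

Conversely, assume (ii), and put $\varphi_\epsilon:=\max(\frac1N\log|s|,\varphi-2\epsilon)$. Near $X\setminus G$ this metric equals $\frac1N\log|s|$ and $s$ has no zeros. Since $(dd^c\log|w|)^d=0$ on $\C^d\setminus\{0\}$, the measure $(dd^c\varphi_\epsilon)^d$ is carried by $G$. If $\psi$ is psh and $\psi\leq\varphi$ on $G$, then (B) gives $\psi-2\epsilon\leq\varphi_\epsilon\leq\varphi$ on $X$. Letting $\epsilon\to0$ proves (i).
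\end{proof}

\begin{proof}[Proof of Theorem \ref{lemn}]
We may assume that $U$ is bounded. The sets $K_r:=\{z:\dist(z,K)\leq r\}$ are regular (see \cite{Kl}), and their polynomial hulls decrease to $K$ as $r\to0$. Fix $r$ such that the hull of $K_r$ lies in $U$. Then $V:=V_{K_r}$ is continuous, and there is $c>0$ with
\begin{equation}\label{Vr}
V=0\ \hbox{ on }K_r,\qquad V\geq3c\ \hbox{ on }\C^d\setminus U .
\end{equation}
By Remark \ref{infty} we can apply Theorem \ref{main} on $\PP^d$, with $\varphi=V$, $G=U$ and $\epsilon=c$. The resulting tuple $s$ has no zero at infinity. So $F:=e^{-cN}s$ is a regular mapping, and
\begin{equation}\label{sep}
|F|\leq e^{-cN}\ \hbox{ on }K_r,\qquad|F|\geq e^{N(V-2c)}\geq e^{NV/3}\ \hbox{ on }\C^d\setminus U .
\end{equation}
It remains to take $N$ with $e^{cN}>\sqrt d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weighted}]
Write $V=V_{K,Q}$, and let $S$ be the support of $\mu_{K,Q}$. Divide $\C^d$ by a grid into cubes of side $1/k$. Let $G_k$ be the union of the open cubes at distance less than $1/k$ from $S$. This set contains almost all of a neighborhood of $S$, so it is dominating. Theorem \ref{main}, with $\epsilon=1/k$, gives regular mappings $F^{(k)}$ of degrees $N_k\geq k$ such that $v_k:=\frac1{N_k}\log|F^{(k)}|$ satisfies $v_k\leq V$ everywhere and $v_k\geq V-1/k$ off $G_k$. This proves (i) and (ii).

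The functions $V_k:=\max(v_k,V-2/k)$ converge uniformly to $V$, so $(dd^cV_k)^d\to\mu_{K,Q}$. The measure $(dd^cv_k)^d$ is the normalized zero measure in (iii). Since $V_k=v_k$ near $\C^d\setminus G_k$, both measures are carried by $G_k$, and by Stokes' theorem they give the same mass to each cube. The diameters of the cubes tend to zero, which proves (iii).

If $Q=0$, then $0\leq\max(v_k,0)\leq V_K$ and $\sup_{G_k}V_K\to0$. This gives the last assertion.
\end{proof}

We give two applications. The {\it filled Julia set} $J^+(F)$ of a regular mapping of degree at least $2$ is the set of points with bounded forward orbit. Its extremal function is the escape rate function of $F$; see \cite{BJ}. The next result extends the approximation theorems of \cite{Li} and \cite{LY} to $\C^d$.

\begin{corollary}
For $K$ and $U$ as in Theorem \ref{lemn}, there is a regular mapping $F$ with $K\subset\operatorname{int}J^+(F)\subset J^+(F)\subset U$. If $K$ is also regular, then $V_K$ is a uniform limit on $\C^d$ of escape rate functions of regular mappings.
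\end{corollary}

\begin{proof}
Choose coordinates so that $0\in K$ and $U\subset B(0,R)$, and take $F$ as in (\ref{sep}). For large $N$ we have $F(K_r)\subset B(0,r)\subset K_r$, so $K_r\subset J^+(F)$. Off $U$ we have $V\geq\max(3c,\log|z|-C)$. Hence $|F(z)|\geq2(R+|z|)$ there for large $N$, and all these points escape. Finally, $K\subset J^+(F)\subset U$ implies $0\leq V_K-V_{J^+(F)}\leq\sup_UV_K$. If $K$ is regular, this bound tends to $0$ as $U$ shrinks to $K$.
\end{proof}

Continuous solutions of $(dd^cu)^d=0$ need not be smooth, and the support of $dd^cu$ need not contain any analytic disk \cite{Du}. They can nevertheless be approximated by solutions of the simplest kind.

\begin{corollary}\label{maximal}
Let $u$ be continuous and psh near a polynomially convex compact set $K\subset\C^d$. Let $E\subset K$ be a compact set disjoint from the support of $(dd^cu)^d$. For each $\epsilon>0$ there are $b>0$ and a polynomial mapping $F:\C^d\to\C^d$ with
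$$b\log|F|\leq u\ \hbox{ on }K,\qquad b\log|F|\geq u-\epsilon\ \hbox{ on }E .$$
In particular, if $(dd^cu)^d=0$ near $K$, then $u$ is a uniform limit on $K$ of real-analytic psh solutions of the same equation, each defined near $K$.
\end{corollary}

\begin{proof}
Take an open set $U\supset K$ which is relatively compact in the domain of $u$, and let $V$ and $c$ be as in (\ref{Vr}). Choose $M>0$ with $|u|<Mc$ on $\overline U$. Put $\varphi=\max(u/M,V-c)$ on $U$ and $\varphi=V-c$ elsewhere. This defines a continuous psh metric on $\mathcal O(1)$ which equals $u/M$ on $K_r$. Apply Theorem \ref{main} with $G=\PP^d\setminus E$ and with $\epsilon/M$ in place of $\epsilon$, and put $b=M/N$. For the last assertion take $E=K$, and note that $\log|F|$ is a real-analytic solution wherever $F\neq0$.
\end{proof}

Corollary \ref{maximal} applies to continuous relative extremal functions in pseudoconvex Runge domains. There it replaces the multipole Green functions of \cite{Ni1} and \cite{Po} by functions of the explicit form $b\log|F|$, on compact sets where the Monge-Amp\`ere measure vanishes nearby. We close with some remarks.

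\begin{enumerate}
\item The number $d$ cannot be lowered in Theorems \ref{lemn} and \ref{weighted}. Every nonempty fiber of a polynomial mapping $\C^d\to\C^{d-1}$ is unbounded.

\item Independent Gaussian polynomials leave many zeros outside. For normalized surface measure on the unit sphere, the expected zero measure of $d$ such polynomials of degree $n$ is $(dd^c\frac12\log B_n)^d$, where $B_n(z)=\sum_{k\leq n}\binom{k+d-1}{d-1}|z|^{2k}$; see \cite{BS}. For $r>1$ its mass in $\{|z|\leq r\}$ is $(n-\frac1{r^2-1}+o(1))^d$. So the expected number of zeros in $\{|z|>r\}$ is asymptotic to $dn^{d-1}/(r^2-1)$.

\item If $K$ is the closure of a bounded domain with $C^1$ boundary, then the interior of $K$ is dominating for $V_K$, since it is not thin at any boundary point. Theorem \ref{main} then gives regular mappings whose zeros all lie in the interior of $K$, with $\frac1N\log|F|\to V_K$ uniformly on the complement of the interior.

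\item The degrees $N$ come from Dirichlet's theorem. Our proof gives no useful bound for $N$ in terms of $\epsilon$, and we do not know whether every sufficiently large degree can be used.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{AS} N. Alon and J. Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.

\bibitem{Au} T. Aubin, \'Equations du type Monge-Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes, \emph{Bull. Sci. Math.}, \textbf{102} (1978), 63-95.

\bibitem{Ar} D. Auroux, Asymptotically holomorphic families of symplectic submanifolds, \emph{Geom. Funct. Anal.}, \textbf{7} (1997), 971-995.

\bibitem{BBL} T. Bayraktar, T. Bloom and N. Levenberg, Random polynomials in several complex variables, \emph{J. Anal. Math.}, \textbf{153} (2024), 219-245.

\bibitem{BJ} E. Bedford and M. Jonsson, Dynamics of regular polynomial endomorphisms of $\C^k$, \emph{Amer. J. Math.}, \textbf{122} (2000), 153-212.

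\bibitem{Be} R. Berman, From Monge-Amp\`ere equations to envelopes and geodesic rays in the zero temperature limit, \emph{Math. Z.}, \textbf{291} (2019), 365-394.

\bibitem{Bi} E. Bishop, Mappings of partially analytic spaces, \emph{Amer. J. Math.}, \textbf{83} (1961), 209-242.

\bibitem{BLL} T. Bloom, N. Levenberg and Yu. Lyubarskii, A Hilbert lemniscate theorem in $\C^2$, \emph{Ann. Inst. Fourier}, \textbf{58} (2008), 2191-2220.

\bibitem{BS} T. Bloom and B. Shiffman, Zeros of random polynomials on $\C^m$, \emph{Math. Res. Lett.}, \textbf{14} (2007), 469-479.

\bibitem{De} J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur $\dbar$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, \emph{Ann. Sci. \'Ecole Norm. Sup.}, \textbf{15} (1982), 457-511.

\bibitem{Do} S. K. Donaldson, Symplectic submanifolds and almost-complex geometry, \emph{J. Differential Geom.}, \textbf{44} (1996), 666-705.

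\bibitem{Du} R. Dujardin, Wermer examples and currents, \emph{Geom. Funct. Anal.}, \textbf{20} (2010), 398-415.

\bibitem{DS} J. Duval and N. Sibony, Polynomial convexity, rational convexity, and currents, \emph{Duke Math. J.}, \textbf{79} (1995), 487-513.

\bibitem{Gu} V. Guedj, Approximation of currents on complex manifolds, \emph{Math. Ann.}, \textbf{313} (1999), 437-474.

\bibitem{GZ} V. Guedj and A. Zeriahi, \emph{Degenerate Complex Monge-Amp\`ere Equations}, EMS Tracts in Mathematics 26, 2017.

\bibitem{Hi} D. Hilbert, \"Uber die Entwickelung einer beliebigen analytischen Function einer Variabeln in eine unendliche nach ganzen rationalen Functionen fortschreitende Reihe, \emph{G\"ottinger Nachrichten} (1897), 63-70.

\bibitem{Ho} L. H\"ormander, Generators for some rings of analytic functions, \emph{Bull. Amer. Math. Soc.}, \textbf{73} (1967), 943-949.

\bibitem{Kl} M. Klimek, \emph{Pluripotential Theory}, Oxford University Press, 1991.

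\bibitem{Li} K. Lindsey, Shapes of polynomial Julia sets, \emph{Ergodic Theory Dynam. Systems}, \textbf{35} (2015), 1913-1924.

\bibitem{LY} K. Lindsey and M. Younsi, Fekete polynomials and shapes of Julia sets, \emph{Trans. Amer. Math. Soc.}, \textbf{371} (2019), 8489-8511.

\bibitem{Mo} J.-P. Mohsen, Construction of negatively curved complete intersections, \emph{Duke Math. J.}, \textbf{171} (2022), 1843-1878.

\bibitem{Ni1} S. Nivoche, Proof of a conjecture of Zahariuta concerning a problem of Kolmogorov on the $\epsilon$-entropy, \emph{Invent. Math.}, \textbf{158} (2004), 413-450.

\bibitem{Ni2} S. Nivoche, Polynomial convexity, special polynomial polyhedra and the pluricomplex Green function for a compact set in $\C^n$, \emph{J. Math. Pures Appl.}, \textbf{91} (2009), 364-383.

\bibitem{Po} E. Poletsky, Approximation of plurisubharmonic functions by multipole Green functions, \emph{Trans. Amer. Math. Soc.}, \textbf{355} (2003), 1579-1591.

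\bibitem{Y} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation I, \emph{Comm. Pure Appl. Math.}, \textbf{31} (1978), 339-411.

\end{thebibliography}
\end{document}
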